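\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{ttt}[theo]{}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{rems}[theo]{Remarks}
\newtheorem*{conv}{Conventions and notations}
\newtheorem*{org}{Organisation of the article}
\newtheorem*{qu}{Question}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\im}{im}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Pb}{\mathbf P}
\newcommand{\kb}{{\overline k}}
\newcommand{\St}{\widetilde S}
\newcommand{\Dt}{\widetilde D}

\title[Del Pezzo surfaces with a Galois invariant nodal curve]{On del Pezzo surfaces of degree one with a Galois invariant nodal curve}
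\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct del Pezzo surfaces of degree one that have a prescribed Galois operation on the 240 exceptional curves and many rational points. Over every field of characteristic zero, they are unirational whenever the Galois group lies in a proper reflection subgroup of $W(E_8)$. This covers every Galois operation that gives rise to a nonconstant Brauer class. Over a number field, they have the Hilbert property for every Galois operation, the maximal one included.
\end{abstract}

\maketitle

\section{Introduction}

A del Pezzo surface $S$ of degree one over an algebraically closed field carries 240 exceptional curves. The permutations of these that preserve intersection numbers form the Weyl group $W(E_8)$ \cite[Theorem~23.9]{Ma}. Over an arbitrary field $k$ of characteristic zero, one therefore obtains an injection $\Gal(l/k) \hookrightarrow W(E_8)$, where $l$ is the field of definition of the 240 curves.

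A.-S.~Elsenhans and J.~Jahnel \cite{EJ} ask which Galois operations occur in the analogous situations of degrees two, three, and four. They realise those that fix a Steiner hexad, and the cubic and quartic surfaces they obtain are unirational. In those degrees, unirationality follows from the existence of one rational point. In degree one, there always is a rational point, the base point of $|{-K_S}|$, but it is unknown in general whether there is a second. This suggests a stronger form of the problem.

\begin{qu}
Given a Galois operation on the 240 exceptional curves, is it realised by a unirational surface? Is it at least realised by a surface with the Hilbert property, i.e.\ one whose set of rational points is not thin \cite[Chapter~3]{Se}?
\end{qu}

Surfaces of Picard rank at least two are unirational by a theorem of J.~Koll\'ar and M.~Mella \cite[Theorem~7 and Corollary~8]{KM}. The first unirational examples of Picard rank one were found only recently, by I.~Cheltsov, K.~Loginov, D.~Orlov, and Yu.~Prokhorov \cite{CLOP}. They are Jacobians of anticanonical pencils on del Pezzo surfaces of higher degree. J.~Demeio, S.~Streeter, and R.~Winter \cite{DSW} established the Hilbert property for members of a particular family, among which there are surfaces of Picard rank one. C.~Salgado and R.~van Luijk \cite{SvL} gave criteria for Zariski density. Surfaces with Galois group $W(E_8)$ are constructed in \cite{VZ} and \cite{KS}, without regard to their rational points.

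Our main result answers the second part of the question for every Galois operation, and the first part for a large class of them.

\begin{theo}
\label{main}
Let $k$ be a field of characteristic zero, $l/k$ a finite Galois extension, and
$$i\colon \Gal(l/k) \hookrightarrow W(E_8)$$
an injective homomorphism. Then there is a del Pezzo surface $S$ of degree one over $k$ with the following properties.
\begin{enumerate}
\item[i)] The field of definition of the 240 exceptional curves is $l$, and $\Gal(l/k)$ operates on them through $i$.
\item[ii)] If\/ $\im i$ lies in a proper reflection subgroup of $W(E_8)$ then $S$ is $k$-unirational.
\item[iii)] If $k$ is finitely generated over $\bbQ$ then $S$ has the Hilbert property.
\end{enumerate}
For fixed $i$, such surfaces are Zariski dense in the moduli space of del Pezzo surfaces of degree one.
\end{theo}

\begin{rems}
i) Up to conjugation, the maximal proper reflection subgroups are
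$$W(E_7 + A_1), \quad W(D_8), \quad W(A_8), \quad W(E_6 + A_2), \quad W(A_4 + A_4),$$
of indices $120$, $135$, $1920$, $2240$, and $48\,384$. The first two are the stabilisers of the nonzero vectors of the $E_8$ lattice modulo $2$. They are the counterparts in degree one of the stabiliser of a Steiner hexad. The hypothesis of ii) holds exactly when the Picard rank is at least two or $\Br(S) \neq \Br(k)$, cf.\ Lemma~\ref{groups}. It holds for every group of prime power order.

ii) We do not prove unirationality for the remaining groups. In particular, we do not know whether a surface with Galois group $W(E_8)$ can be unirational. As far as we are aware, the Hilbert property was not known for any such surface before.
\end{rems}

The surfaces we construct contain a Galois invariant anticanonical curve with a split node. Assertions ii) and iii) are then instances of two criteria, which apply to given surfaces and involve no genericity assumption.

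\begin{theo}
\label{uni}
Let $S$ be a del Pezzo surface of degree one over a field $k$ of characteristic zero, and let $D \subset S$ be a singular anticanonical curve defined over $k$. Suppose that $\Br(S)/\Br(k)$ is nonzero. If $D$ has a non-split node then suppose, in addition, that this group is not killed by $2$. Then $S$ is $k$-unirational.
\end{theo}

\begin{theo}
\label{hilb}
Let $S$ be a del Pezzo surface of degree one over a finitely generated extension $k$ of\/ $\bbQ$. If $S$ contains a nodal anticanonical curve defined over $k$ then $S$ has the Hilbert property.
\end{theo}

Every del Pezzo surface of degree one that is not of the form $y^2 = x^3 + a_6(u,v)$ satisfies the hypothesis of Theorem~\ref{hilb} over an extension of degree at most twelve.

\begin{rems}
i) For Theorem~\ref{uni}, we run the construction of \cite{CLOP} backwards, twisting the elliptic fibration by a cocycle of translations. For a cocycle of order two given by a root, this is done in \cite[Section~5]{CLOP} over $\bbR$, and A.~Massarenti \cite{Mas} uses the same inverse construction over function fields. We use all cocycles. Hilbert's Theorem~90 then provides a rational curve on the twist. This curve also settles the case that the twist is a minimal conic bundle, and hence does not come from a del Pezzo surface.

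ii) For Theorem~\ref{hilb}, we observe that the point of order two on the nodal curve is always rational. It is the base point of a Halphen pencil, which meets the anticanonical pencil in just the way required by the double fibration method of P.~Corvaja and U.~Zannier \cite{CZ} and J.~Demeio \cite{De}. Zariski density, which that method takes as an input, is known from \cite{SvL}. C.~Shramov \cite{Shr} uses a similar pencil in degree two.

iii) The parametrisation of anticanonical pairs by a torus goes back to E.~Looijenga \cite{Lo}. A.~Kumar and T.~Shioda \cite{KS} use it to control Galois operations. Assertion i) of Theorem~\ref{main}, taken by itself, is a consequence of this circle of ideas. Our contribution lies in ii) and iii).
\end{rems}

\begin{org}
Section~\ref{zwei} collects standard facts. In Section~\ref{drei}, we construct the surfaces. Theorem~\ref{uni} is proved in Section~\ref{vier}. Section~\ref{fuenf} contains the proofs of Theorems~\ref{hilb} and~\ref{main}. We end with applications to real density and to complex threefolds, in Sections~\ref{sechs} and~\ref{sieben}.
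\end{org}

\begin{conv}
All fields are of characteristic zero. We write $\kb$ for an algebraic closure of $k$. A node is {\em split\/} if its two tangent directions are defined over $k$.
\end{conv}

\section{Generalities on del Pezzo surfaces of degree one}
\label{zwei}

\begin{ttt}[The Picard group]
Let $I$ be the lattice with orthogonal basis $h, e_1, \ldots, e_8$, where $h^2 = 1$ and $e_j^2 = -1$. Put
$$\kappa := -3h + e_1 + \cdots + e_8 \quad\text{and}\quad \Lambda := \kappa^\perp .$$
Then $I = \bbZ\kappa \oplus \Lambda$, and $\Lambda$ is the negative definite $E_8$ lattice. The isometries of $I$ that fix $\kappa$ form the group $W(E_8)$. The roots of $\Lambda$ are the vectors $e + \kappa$ with $e^2 = e\kappa = -1$.

Let $S$ be a del Pezzo surface of degree one. A {\em marking\/} of $S$ is an isometry $\varphi\colon I \to \Pic(S_\kb)$ that sends $\kappa$ to $K_S$. For every marking, $\varphi(e_1), \ldots, \varphi(e_8)$ are the classes of disjoint exceptional curves, and $\varphi(h)$ defines their contraction to $\Pb^2$ \cite[Sections~25 and~26]{Ma}. We say that the Galois group {\em operates through\/} $i$ if there is a marking such that $\sigma \circ \varphi = \varphi \circ i(\sigma)$ for all $\sigma$.

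A marking turns $\Lambda$ into a Galois module. As $S(k) \neq \emptyset$, the Hochschild--Serre spectral sequence gives
$$\Br(S)/\Br(k) \cong H^1(k, \Pic(S_\kb)) = H^1(k,\Lambda) \, .$$
\end{ttt}

\begin{ttt}[The elliptic fibration]
\label{ell}
The surface $S$ may be written in the form
\begin{equation}
\label{weier}
y^2 = x^3 + a_2(u,v)x^2 + a_4(u,v)x + a_6(u,v)
\end{equation}
in $\Pb(1,1,2,3)$, with $a_j$ a binary form of degree $j$. The anticanonical pencil is given by $t = u/v$ and has a single base point $O$. Blowing it up, we obtain a relatively minimal elliptic surface $\pi\colon E \to \Pb^1$. Its anticanonical class is the class $F$ of a fibre. All geometric fibres are integral. Some are singular, as the Euler number of $E$ is twelve.

The smooth locus $E^0$ of $\pi$ is a group scheme over $\Pb^1$. For a singular fibre $D$ over a rational point, the group $D^0 := D \cap E^0$ is $\Ga$ in the case of a cusp, $\Gm$ in the case of a split node, and the norm one torus of a quadratic extension otherwise. In each case, $D^0$ is a $k$-rational curve.

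Since the fibres are integral, restriction to the generic fibre $E_\eta$ is an isomorphism of Galois modules \cite[Theorem~1.3]{Shi}
\begin{equation}
\label{mw}
\Lambda \cong E_\eta(\kb(t)) \, .
\end{equation}
The translation by $\lambda \in \Lambda$ extends to an automorphism $\tau_\lambda$ of $E_\kb$.
\end{ttt}

\begin{lem}
\label{groups}
For a subgroup $g \subseteq W(E_8)$, the following are equivalent.
\begin{enumerate}
\item[a)] One has $\Lambda^g \neq 0$ or $H^1(g,\Lambda) \neq 0$.
\item[b)] The group $g$ fixes a nonzero element of $\Lambda_\bbQ/\Lambda$.
\item[c)] The group $g$ is contained in a proper reflection subgroup.
\end{enumerate}
\end{lem}

\begin{proof}
The equivalence of a) and b) is read off from the exact sequence
$$0 \longrightarrow \Lambda^g \otimes \bbQ/\bbZ \longrightarrow (\Lambda_\bbQ/\Lambda)^g \longrightarrow H^1(g,\Lambda) \longrightarrow 0 \, .$$

Let $\xi \in \Lambda_\bbQ \setminus \Lambda$. The stabiliser of $\xi + \Lambda$ in $W(E_8)$ is the image of the stabiliser of $\xi$ in the affine Weyl group $\Lambda \rtimes W(E_8)$. It is hence generated by reflections \cite[Chapter~V, \S3.3]{Bou}. It contains the reflection in a root $r$ if and only if $r\xi \in \bbZ$. Since $\Lambda$ is unimodular and generated by its roots, this fails for some $r$. Thus, b) implies c).

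Conversely, the roots of a proper reflection subgroup form a simply laced root system, whose span contains no further roots. This span is therefore a proper sublattice of $\Lambda$. So there is some $\xi \in \Lambda_\bbQ \setminus \Lambda$ that pairs integrally with it, and $\xi + \Lambda$ is fixed by the subgroup.
\end{proof}

The list of maximal subgroups given in the introduction is that of A.~Borel and J.~de Siebenthal \cite{BdS}. A $p$-group satisfies b), as it fixes a nonzero vector in $\Lambda/p\Lambda$.

\section{Surfaces with a nodal curve and prescribed Galois operation}
\label{drei}

Let $D_0$ be the curve obtained from $\Pb^1$ by identifying $0$ and $\infty$ to a node. Its smooth locus is $\Gm$. Over any field $l$, there is the isomorphism
$$(\deg,\nu)\colon \Pic(D_{0,l}) \longrightarrow \bbZ \times l^* \, , \qquad \textstyle \sum n_j (z_j) \mapsto (\sum n_j, \prod z_j^{n_j}) \, .$$

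\begin{defi}
A {\em framed surface\/} over $l$ is a triple $(S,\iota,\varphi)$. Here, $S$ is a del Pezzo surface of degree one, all of whose exceptional curves are defined over $l$, the map $\iota\colon D_{0,l} \to S$ is an isomorphism onto an anticanonical curve such that $\iota(1) = O$, and $\varphi$ is a marking. Its {\em period\/} is the homomorphism
$$\chi := \nu \circ \iota^* \circ \varphi\colon I \longrightarrow l^* \, .$$
\end{defi}

Any other anticanonical curve meets $\iota(D_0)$ only in $O$, so that $\chi(\kappa) = 1$. We thus identify $\chi$ with its restriction to $\Lambda$.

\begin{lem}
\label{torelli}
{\rm a)} A homomorphism $\chi\colon \Lambda \to l^*$ is the period of a framed surface if and only if $\chi(r) \neq 1$ for every root $r$.

{\rm b)} Between two framed surfaces of the same period, there is exactly one isomorphism.
\end{lem}

\begin{proof}
a) On a framed surface, the exceptional curve of class $\varphi(e)$ meets $\iota(D_0)$ in the point $\iota(\chi(e+\kappa))$. It does not pass through $O$, since otherwise it would be a component of an anticanonical curve. The condition is therefore necessary.

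Conversely, let $\chi$ satisfy the condition, and extend it to $I$ by $\chi(\kappa) = 1$. Embed $D_0$ into $\Pb^2_l$ by the invertible sheaf of degree three with $\nu = \chi(h)$. The points $\chi(e_1), \ldots, \chi(e_8) \in \Gm(l)$ are distinct, because the differences of the $e_j$ are roots. Let $S$ be their blow-up, with its obvious marking. The strict transform $D \cong D_0$ is anticanonical and satisfies $D^2 = 1$. One has $\nu \circ \iota^* \circ \varphi = \chi$, as this is true on the basis.

An integral curve $C \subset S_{\overline l}$ with $DC \leq 0$ is disjoint from $D$. By the Hodge index theorem and adjunction, its class is then a root on which $\chi$ takes the value $1$. This is excluded, so $-K_S$ is ample. Finally, $\chi(\kappa) = 1$ shows that $\iota(1) = O$.

b) The contraction defined by $\varphi(h)$ maps $\iota(D_0)$ isomorphically onto a plane cubic, which is embedded by the complete linear system of $\iota^*\varphi(h)$. The points blown up are the $\chi(e_j)$. Hence, every framed surface of period $\chi$ is isomorphic to the one just constructed. An automorphism that preserves the marking descends to an automorphism of $\Pb^2$ fixing eight points in general position. It is thus the identity.
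\end{proof}

\begin{prop}
\label{exist}
Let $l/k$ be a finite Galois extension and $i\colon \Gal(l/k) \hookrightarrow W(E_8)$ an injective homomorphism. Then there is a del Pezzo surface of degree one over $k$ on which the Galois group operates through $i$, and which contains an anticanonical curve over $k$ with a split node. These surfaces are Zariski dense in the moduli space.
\end{prop}

\begin{proof}
Let $T$ be the $k$-torus whose character lattice is $\Lambda$, with Galois operation $i$. Its rational points are the homomorphisms $\chi\colon \Lambda \to l^*$ such that
\begin{equation}
\label{equiv}
\sigma \circ \chi = \chi \circ i(\sigma) \quad\text{for all } \sigma \in \Gal(l/k) \, .
\end{equation}
As $k$ is infinite, $T(k)$ is Zariski dense in $T$ \cite[Corollary~18.3]{Bor}. We may therefore choose $\chi \in T(k)$ in the open subset $T^0$ on which no root takes the value $1$. Let $(S',\iota,\varphi)$ be a framed surface over $l$ of period $\chi$.

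Its conjugate by $\sigma$ has period $\sigma \circ \chi$. By (\ref{equiv}), this is the period of $(S',\iota,\varphi \circ i(\sigma))$. Lemma~\ref{torelli}.b) now yields a unique $\sigma$-semilinear automorphism $u_\sigma$ of $S'$ such that
$$u_\sigma \circ \iota = \iota \circ \sigma \quad\text{and}\quad (u_\sigma)_* \circ \varphi = \varphi \circ i(\sigma) \, .$$
Uniqueness implies $u_\sigma u_\tau = u_{\sigma\tau}$. As $S'$ is projective, this descent datum is effective. We obtain a surface $S$ over $k$ with the required Galois operation, and $\iota$ descends to an embedding of $D_{0,k}$.

The construction in Lemma~\ref{torelli} works in families and defines a morphism from $T^0_\kb$ to the moduli space. Its image contains every surface with a nodal anticanonical curve, so it is dominant. The density assertion follows from the density of $T(k)$.
\end{proof}

\section{Twisting}
\label{vier}

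In this section, $S$ is an arbitrary del Pezzo surface of degree one over $k$. Let $c \in H^1(k,\Lambda)$ be a class of order $n > 1$, represented by a cocycle $(c_\sigma)$. Twisting the projective surface $E$ by the cocycle $(\tau_{c_\sigma})$, we obtain a smooth projective surface
$$\pi_c\colon E_c \longrightarrow \Pb^1$$
over $k$ that becomes isomorphic to $E \to \Pb^1$ over $\kb$. The smooth locus of $\pi_c$ is a torsor under $E^0$. On a fibre, the class of this torsor is the image of $c$ under specialisation of sections.

\begin{lem}
\label{twist}
{\rm a)} There is a dominant rational map $E_c \dashrightarrow S$ over $k$.

{\rm b)} For every divisor $A$ on $E_c$ defined over $k$, the number $AF$ is divisible by $n$.

{\rm c)} The surface $E_c$ is a conic bundle over a curve of genus zero, or the blow-up of a closed point on a del Pezzo surface of degree $d$, where $n \mid d$.
\end{lem}

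\begin{proof}
a) Choose $A$ over $k$ with $m := AF > 0$. Then $P \mapsto m(P) - A$ defines a finite surjective morphism from the generic fibre of $\pi_c$ to its Jacobian $E_\eta$.

b) By (\ref{mw}), the class of the generic fibre is the image of $c$ under the inflation map $H^1(k,\Lambda) \to H^1(k(t),E_\eta)$. This map is injective, so the class is of order $n$. The order of a torsor under an elliptic curve divides the degree of each of its divisors.

c) One has $K_{E_c}^2 = 0$, so $E_c$ is not a del Pezzo surface. If it is $k$-minimal then it is a conic bundle, by Iskovskikh's classification \cite[Theorem~1]{Is}.

Otherwise, there is a Galois orbit of disjoint exceptional curves $L_1, \ldots, L_d$. These are sections, because $-K_{E_c} = F$. Hence, $n \mid d$ by b). Contracting them yields a surface $Z$ with $K_Z^2 = d > 0$. For an integral curve $C \subset Z_\kb$ with strict transform $C'$, one has
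$$-K_Z C = (F + L_1 + \cdots + L_d)\, C' \, .$$
This is positive if $C'$ is horizontal. If not then $C'$ is a whole fibre, the fibres being integral, and the number is equal to $d$. Thus, $-K_Z$ is ample.
\end{proof}

\begin{prop}
\label{crit}
The surfaces $E_c$ and $S$ are $k$-unirational in each of the following cases.
\begin{enumerate}
\item[i)] There is a nonconstant morphism from $\Pb^1_k$ to a fibre of $\pi_c$.
\item[ii)] The set $E_c(k)$ is Zariski dense.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{twist}.a), it suffices to treat $E_c$. We follow the alternative of Lemma~\ref{twist}.c).\smallskip

\noindent
{\em First case.} $E_c$ is the blow-up of a del Pezzo surface $Z$ of degree $d \geq 2$.

\noindent
For $d \geq 3$, the surface $Z$ is unirational as soon as it has a rational point outside its exceptional curves \cite[Theorem~29.4]{Ma}. Such a point clearly exists under ii). Under i), the image of the fibre is an integral anticanonical curve on $Z$ with infinitely many rational points, which suffices as well.

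For $d = 2$, the surface $Z$ is unirational if it admits a nonconstant morphism from $\Pb^1_k$ \cite[Theorem~3.2]{STV}. It is also unirational if it has a rational point outside the exceptional curves and the ramification curve \cite[Corollary~3.3]{STV}. These results apply under i) and ii), respectively.\smallskip

\noindent
{\em Second case.} $E_c$ is a conic bundle.

\noindent
As $E_c(k) \neq \emptyset$, the base is a projective line. Write $s\colon E_c \to \Pb^1$ for the conic bundle. It is enough to find a morphism $\Pb^1_k \to E_c$ on which $s$ is nonconstant. Indeed, the pull-back of the conic bundle along the composition has a section, and is hence a $k$-rational surface dominating $E_c$.

A conic has intersection number two with $-K_{E_c} = F$. Therefore, $s$ is of degree two on every fibre of $\pi_c$. Under i), we are done.

Assume ii). Let $Y$ be the generic fibre of $\pi_c$ and $H$ the divisor class of degree two on $Y$ defined by $s$. Let $m\colon Y \to Y$ send $P$ to the point linearly equivalent to $3(P) - H$. Geometrically, with a ramification point of $s$ as the origin, $m$ is the multiplication by three and $s$ is the quotient by $\pm1$. Hence,
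$$s \circ m = R(s,t) \quad\text{for some } R \in k(s,t) \, .$$
As a function of $s$, the map $R$ has exactly the four branch points of $s|_Y$ as its critical values.

Suppose that $R$ does not depend on $t$. Then neither do these branch points. So $Y$ is given over $\kb(t)$ by an equation $w^2 = a(t)q(s)$, i.e.\ it is a quadratic twist of a constant curve. All singular fibres of $E_\kb$ are then of type $I_0^*$, which contradicts \ref{ell}.

Consequently, $R(s_0,t)$ is a nonconstant function of $t$ for all but finitely many $s_0$. By ii), we may choose such an $s_0 \in k$ for which the conic $C = s^{-1}(s_0)$ is smooth and has a rational point. As $C$ is horizontal for $\pi_c$, the map $m$ restricts to a morphism $\Pb^1_k \cong C \to E_c$. Its composition with $s$ is $R(s_0,\pi_c|_C)$, which is nonconstant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uni}]
If $D$ has a cusp or a split node then $H^1(k,D^0) = 0$, by Hilbert's Theorem~90 in its additive or multiplicative form. In this case, let $c$ be any nonzero class in $H^1(k,\Lambda)$. If the node is non-split then $H^1(k,D^0)$ is killed by $2$, and we take a nonzero class $c \in 2H^1(k,\Lambda)$.

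Either way, $c$ maps to zero in $H^1(k,D^0)$. The smooth locus of the corresponding fibre of $\pi_c$ is therefore isomorphic to $D^0$, which is a $k$-rational curve. Proposition~\ref{crit}.i) applies.
\end{proof}

\begin{rem}
If $\Br(S)/\Br(k)$ has an element of order five then no singular curve is needed. Indeed, a conic bundle over a curve of genus zero has a divisor $A$ with $AF = 4$. So Lemma~\ref{twist} forces $E_c$ to be the blow-up of a del Pezzo surface of degree five. Such a surface is always $k$-rational \cite{Sw}.
\end{rem}

\section{A second fibration and the Hilbert property}
\label{fuenf}

Let $S$ contain a nodal anticanonical curve $D$ over $k$, which we take to be given by $u = 0$. Modulo $u$, the cubic in (\ref{weier}) has a double root and a simple one. The simple root is rational and lifts to a root $x_0 + x_1t + \cdots \in k[[t]]$. Using $x - x_0v^2 - x_1uv$ as a new coordinate, we arrive at the equation
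\begin{equation}
\label{normal}
y^2 = x^3 + a_2x^2 + a_4x + u^2b_4 \, , \qquad a_4(0,1) \neq 0 \, .
\end{equation}
The point $b = (0:1:0:0)$ is the point of order two on $D^0$.

Let $\St$ be the blow-up of $S$ in $O$ and $b$. We write $\Sigma$ and $\Gamma$ for the respective exceptional curves and $\Dt$ for the strict transform of $D$. Each of $\Sigma$ and $\Gamma$ meets $\Dt$ transversally in a single point. Let $\pi_1\colon \St \to \Pb^1$ be the fibration given by $t$.

\begin{lem}
\label{halphen}
{\rm a)} The function $\mu = x/u^2$ defines a morphism $\pi_2\colon \St \to \Pb^1$, whose generic fibre is a geometrically connected curve of genus one.

{\rm b)} The only integral curve on $\St_\kb$ contracted by both $\pi_1$ and $\pi_2$ is $\Dt$.

{\rm c)} If $k \subseteq \bbC$ then $(\St \setminus \Dt)(\bbC)$ is simply connected.
\end{lem}

\begin{proof}
a) The forms $x$ and $u^2$ have $b$ as their only common zero on $S$. Put $v = 1$. Then $t$ and $y$ are local parameters at $b$, and
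$$a_4(0)\,x \equiv y^2 - b_4(0)\,t^2$$
modulo terms of order three. This quadratic form is coprime to $t^2$. Hence, one blow-up resolves $\mu$, and $\mu$ is nonconstant on $\Gamma$.

Substituting $x = \mu t^2$ and $y = tw$ in (\ref{normal}), we find that the generic fibre is birational to
$$w^2 = Q := \mu^3t^4 + \mu^2t^2a_2(t) + \mu a_4(t) + b_4(t) \, .$$
The polynomial $Q$ is of degree four in $t$. A repeated factor involving $\mu$ would make the generic fibre of $\pi_1$ singular. A nonconstant factor in $k[t]$ would divide both $t^4$ and $a_4(t)$, which is impossible. So $Q$ is square-free, and the genus is one.

b) The curves contracted by $\pi_1$ are $\Dt$, $\Gamma$, and the fibres with $u \neq 0$. On all of them except $\Dt$, the function $\mu$ is nonconstant.

c) The surface $\St(\bbC)$ is simply connected and $\Dt$ is irreducible. The fundamental group in question is therefore generated by the conjugates of a small loop around $\Dt$. Such a loop may be chosen within $(\Gamma \setminus \Dt)(\bbC) \cong \bbC$, where it is contractible.
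\end{proof}

For the remainder of this section, $k$ is finitely generated over $\bbQ$. We use the following three results.

\begin{enumerate}
\item[i)] A del Pezzo surface of degree one over a field of characteristic zero has Zariski dense rational points if its elliptic fibration has a nodal fibre over a rational point \cite[Theorem~1.4]{SvL}.
\item[ii)] A curve of genus at least two over $k$ has only finitely many rational points \cite[Chapter~VI]{FW}.
\item[iii)] There is an integer $N > 0$ that kills the $k$-rational torsion of every elliptic curve over $k$.
\end{enumerate}

Assertion iii) follows from Merel's uniform bound for number fields of bounded degree \cite{Me}. In fact, on a model of $k$ over $\bbQ$, the closed points of some bounded degree are Zariski dense, and torsion injects under good reduction at such a point.

\begin{lem}
\label{fibres}
Let $j \in \{1,2\}$.

{\rm a)} There is a curve $Z_j \subset \St$ such that the fibre of $\pi_j$ through any point of $\St(k) \setminus Z_j$ is an elliptic curve of positive rank over $k$.

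{\rm b)} Let $V$ be a normal integral surface and $V \to \St$ a finite surjective morphism. Suppose that some component of the branch curve is not contracted by $\pi_j$. Then all but finitely many fibres of $V \to \St \stackrel{\pi_j}{\to} \Pb^1$ have only finitely many $k$-rational points.
\end{lem}

\begin{proof}
a) Over the open subset of $\Pb^1$ where $\pi_j$ is smooth, an ample divisor defines a finite morphism to the relative Jacobian, as in Lemma~\ref{twist}.a). Take for $Z_j$ the union of the singular fibres and the closure of the preimage of the $N$-torsion.

b) The generic fibre is a smooth integral curve, so its geometric components are conjugate. One of them is a ramified cover of a curve of genus one. Hence, they all have genus at least two. This remains true for all but finitely many fibres, and ii) applies.
\end{proof}

The next argument is that of \cite{CZ} and \cite{De}. We give it in full, as it is short in our situation.

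\begin{proof}[Proof of Theorem~\ref{hilb}]
{\em First step.} The covers.

\noindent
Suppose that $S(k)$ is thin. Then there are a curve $Z \subset \St$ and finitely many finite surjective morphisms $f\colon V \to \St$ of degree at least two such that every point of $\St(k) \setminus Z$ lifts to a rational point on one of the $V$. We may assume each $V$ to be normal and geometrically integral.

By Lemma~\ref{halphen}.c) and the purity of the branch locus, each $f$ has a branch curve different from $\Dt$. Call $f$ {\em of the first kind\/} if it has a branch curve that is not contracted by $\pi_1$, and {\em of the second kind\/} otherwise. A cover of the second kind is \'etale over all but finitely many fibres of $\pi_1$. By Lemma~\ref{halphen}.b), it has a branch curve that is not contracted by $\pi_2$.

Enlarge $Z$ so that it contains $Z_1$, $Z_2$, all branch curves, and the finitely many fibres that are exceptional in Lemma~\ref{fibres}.b).\smallskip

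\noindent
{\em Second step.} Moving along $\pi_2$.

\noindent
By i), there is a rational point outside $Z$. The fibre of $\pi_2$ through it has infinitely many rational points. Only finitely many of them lie on $Z$ or lift to a cover of the second kind. Let $P$ be one that does neither.\smallskip

\noindent
{\em Third step.} Moving along $\pi_1$.

\noindent
Let $C$ be the fibre of $\pi_1$ through $P$, with origin $P$. It is an elliptic curve of positive rank, over which the covers of the second kind are \'etale. Let $M$ be the factorial of the largest degree of a cover.

We claim that no point $P' \in M \cdot C(k)$ lifts to a cover of the second kind. Otherwise, let $C'$ be the component of the preimage of $C$ that contains a rational lift, and take this lift as its origin. The covering map is then $z \mapsto P' + \psi(z)$, for an isogeny $\psi\colon C' \to C$ of degree dividing $M$. The dual isogeny shows that $-P' \in M \cdot C(k) \subseteq \psi(C'(k))$. So the origin $P$ lifts too, contrary to its choice.

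On the other hand, $M \cdot C(k)$ is infinite. Only finitely many of its points lie on $Z$ or lift to a cover of the first kind. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take any surface provided by Proposition~\ref{exist}. It satisfies i), since $i$ is injective and the exceptional curves generate the Picard group. It satisfies iii) by Theorem~\ref{hilb}.

For ii), put $g := \im i$ and use Lemma~\ref{groups}. If $\Lambda^g \neq 0$ then the Picard rank is at least two and \cite[Theorem~7 and Corollary~8]{KM} applies. Otherwise, $\Br(S)/\Br(k) \cong H^1(g,\Lambda) \neq 0$. As the node is split, Theorem~\ref{uni} completes the proof.
\end{proof}

\begin{rem}[The case that $k$ is a number field]
The invariants of a Weyl group form a polynomial ring. By Hilbert's irreducibility theorem, $W(E_8)$ and all of its reflection subgroups are thus Galois groups over $k$. In particular, over every number field, the surfaces with Galois group $W(E_8)$ and the Hilbert property are Zariski dense in the moduli space. The same holds for the unirational surfaces whose Galois group is any one of the five maximal proper reflection subgroups.
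\end{rem}

\section{An application: Density in the real topology}
\label{sechs}

The two fibrations also control the closure of the rational points in the real locus. Again, there is no restriction on the Galois operation.

\begin{theo}
Let $k \subset \bbR$ be finitely generated over $\bbQ$, and let $S$ be a del Pezzo surface of degree one over $k$ that contains a nodal anticanonical curve defined over $k$. Then $S(k)$ is dense in the connected component of $S(\bbR)$ that contains $O$.
\end{theo}

\begin{proof}
Let $\Omega \subseteq \St(\bbR)$ be the closure of the nonempty set $\St(k) \setminus (Z_1 \cup Z_2)$. For a point of this set and $j \in \{1,2\}$, the connected component of the real fibre of $\pi_j$ through the point lies in $\Omega$, by Lemma~\ref{fibres}.a). Passing to limits, we obtain the following.

\begin{enumerate}
\item[($*$)] If $\pi_j$ is a submersion at $P \in \Omega$ then $\Omega$ contains the arc through $P$ of the fibre of $\pi_j$, within any product chart for $\pi_j$ around $P$.
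\end{enumerate}

Let $U \subseteq \St$ be the dense open subset on which $(\pi_1,\pi_2)$ is \'etale. Applying ($*$) twice shows that $\Omega \cap U(\bbR)$ is open. Its characteristic function $\varepsilon$ is therefore locally constant on $U(\bbR)$.

Consider a curve in $\St \setminus U$ other than $\Dt$. By Lemma~\ref{halphen}.b), the fibres of one of the two fibrations are transversal to it at all but finitely many points. So ($*$) shows that $\varepsilon$ does not jump across this curve. As finite sets do not disconnect open subsets of a real surface, $\varepsilon$ extends to a locally constant function on $(\St \setminus \Dt)(\bbR)$.

Whether $\varepsilon$ jumps across $\Dt$ at a smooth point depends only on the connected component of that point in $D^0(\bbR)$. This group is a circle or $\bbR^*$, so each component contains $O$ or $b$. The lines $(\Sigma \setminus \Dt)(\bbR)$ and $(\Gamma \setminus \Dt)(\bbR)$ are connected, and they approach $\Dt$ at these two points from both sides. Hence, there is no jump, and $\varepsilon$ extends to a locally constant function on $\St(\bbR)$.

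Finally, a fibre of $\pi_1$ through a point of $\St(k) \setminus (Z_1 \cup Z_2)$ has positive rank, so that $\Omega$ contains its real component meeting the zero section $\Sigma$. Choosing the point in $U$, this component meets $U(\bbR)$. Thus, $\varepsilon = 1$ on the connected component of $\St(\bbR)$ that contains $\Sigma(\bbR)$.
\end{proof}

\section{Another application: Complex threefolds}
\label{sieben}

Over the function field of a complex curve, every twist $E_c$ has many rational points. The singular curve in Theorem~\ref{uni} may then be dispensed with. The criterion in \cite{Mas} concerns twists that come from del Pezzo surfaces of degree two.

\begin{theo}
Let $k$ be the function field of a complex curve, and let $S$ be a del Pezzo surface of degree one over $k$ whose Galois group lies in a proper reflection subgroup of $W(E_8)$. Then $S$ is $k$-unirational.

In particular, a complex threefold that is fibred over $\Pb^1$ in del Pezzo surfaces of degree one is unirational if the monodromy on the 240 exceptional curves lies in such a subgroup.
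\end{theo}

\begin{proof}
If the Picard rank is at least two then \cite{KM} applies. Otherwise, Lemma~\ref{groups} provides a nonzero class $c \in H^1(k,\Lambda)$. The surface $E_c$ is geometrically rational. It therefore has a rational point over $k$ \cite{GHS}, and its rational points are Zariski dense \cite[Theorem~IV.6.10]{Ko}. Proposition~\ref{crit}.ii) gives the first assertion. The second is the case $k = \bbC(z)$.
\end{proof}

\frenchspacing
\end{document}
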